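# Lagrange's four-square theorem in primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large integer $n\equiv4\pmod{24}$ is a sum of four squares of primes. More generally, we prove a local–global principle in prime variables for a class of quaternary quadratic forms that contains all non-degenerate diagonal forms. We also obtain the asymptotic formula for the prime solutions of a generic quadratic equation in seven variables, including the translation-invariant case. Eight variables were previously required.

## 1. Introduction

### 1.1. Four variables

Hua [11] proved in 1938 that every large $n\equiv5\pmod{24}$ is a sum of five squares of primes, and that almost every $n\equiv4\pmod{24}$ is a sum of four. It has long been conjectured that

$$n=x_1^2+x_2^2+x_3^2+x_4^2\tag{1}$$

is soluble in primes for every large $n\equiv4\pmod{24}$. The strongest previous results are of three kinds.

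* Kumchev and Zhao [14] showed that there are $O(X^{11/32})$ exceptions up to $X$.
* Brüdern and Fouvry [1] solved (1) in almost-primes, and Heath-Brown and Tolev [10] with one prime and three almost-primes. Tsang and Zhao [23] solved it with every variable having at most four prime factors.
* Greaves [6] solved (1) with two primes and two unrestricted integers. Very recently Sun [21] solved it with two primes and two almost-primes.

We prove the conjecture.

**Theorem 1.** *Every sufficiently large integer $n\equiv4\pmod{24}$ is a sum of four squares of primes. The number of representations is at least $n\exp(-201(\log\log n)^2)$.*

Call an integral binary form $ax^2+bxy+cy^2$ *admissible* if $ac(b^2-4ac)\ne0$.

**Theorem 2.** *Let $Q(x)=Q_1(x_1,x_2)+Q_2(x_3,x_4)$, with $Q_1$ and $Q_2$ admissible. Let $\mathcal I$ be a compact subset of the open interval $Q((0,1)^4)$, and let $N$ be an integer that is sufficiently large in terms of $Q$ and $\mathcal I$. Suppose that $t$ is a non-zero integer, that $t/N^2\in\mathcal I$, and that $Q(x)=t$ is soluble in $(\mathbb Z_p^\times)^4$ for every prime $p$. Then $Q(x)=t$ has at least*
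$$N^2\exp(-201(\log\log N)^2)$$
*solutions in primes $x_1,\dots,x_4\le N$.*

To deduce Theorem 1, take $N=\lceil\sqrt n\rceil$ and $\mathcal I=[1/2,1]$. For $p=2,3$, the number $n-3$ is the square of a $p$-adic unit. For $p\ge5$, the Cauchy–Davenport theorem shows that sums of four non-zero squares cover at least $\min(p,2p-5)=p$ classes modulo $p$, and Hensel's lemma applies.

The same check shows, for example, that $p_1^2+p_2^2-p_3^2-p_4^2=24$ has infinitely many prime solutions. We do not obtain an asymptotic formula in four variables.

### 1.2. Seven variables

For non-diagonal forms, Liu [17] counted prime solutions for generic forms in ten variables, Zhao [24] for non-degenerate forms in nine, and Green [7] for generic forms in eight. See [2] for further cases in eight variables. Keil [13] studied translation-invariant forms in dense sets, and gave the asymptotic count in primes as a motivation. Such forms have since been treated in dense sets of primes in eight variables [19].

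Write an integral form in $s$ variables as $Q(x)=\frac12x^THx$, with $H$ symmetric. Call $Q$ *generic* if $H$ has rank at least $5$ and every $4\times4$ minor whose row and column sets share exactly two indices is non-zero. For $s\ge7$ this is a non-empty Zariski-open condition. It remains so among translation-invariant forms, those with $H\mathbf 1=0$, because any principal $6\times6$ block of such a matrix can be prescribed freely.

Let $w\ge0$ be smooth and compactly supported in $(0,1)^s$. For a compact open set $U\subseteq\mathbb Z_p^s$, put
$$\mu_p(U)=\lim_{k\to\infty}p^k\operatorname{vol}\{x\in U:Q(x)\equiv t\bmod p^k\}.$$
The local densities are
$$\sigma_p=\Big(1-\frac1p\Big)^{-s}\mu_p\big((\mathbb Z_p^\times)^s\big),\qquad \sigma_\infty=\lim_{\varepsilon\to0}\frac1{2\varepsilon}\int_{|Q(y)-t/N^2|\le\varepsilon}w(y)\,dy.$$

**Theorem 3.** *Let $Q$ be generic in $s\ge7$ variables. For every $A>0$, uniformly in $t\in\mathbb Z$,*
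$$\sum_{Q(x)=t}w(x/N)\Lambda(x_1)\cdots\Lambda(x_s)=N^{s-2}\sigma_\infty\prod_p\sigma_p+O\big(N^{s-2}(\log N)^{-A}\big).$$

### 1.3. The method

A typical sum of two squares has too few representations for one of them to use two primes. This defeats a direct application of Cauchy's inequality to (1). We therefore count only solutions with
$$P_1\mid x_1^2+x_2^2,\qquad P_2\mid x_3^2+x_4^2,$$
where each $P_j$ is a product of $K\asymp\log\log n$ small primes congruent to $1$ modulo $4$.

Then $x_1+ix_2=\gamma\zeta$, where $\gamma$ is one of $2^K$ Gaussian integers of norm $P_1$, and equation (1) does not depend on $\gamma$. Cauchy's inequality in $\zeta$ removes $x_3$ and $x_4$. The diagonal terms $\gamma=\gamma'$ form a proportion $2^{-K}$ of the total, which outweighs the logarithmic losses.

Each off-diagonal term involves the real and imaginary parts of $\gamma\zeta$ and $\gamma'\zeta$. These are four pairwise independent linear forms in two variables. The term is therefore controlled by the Gowers $U^3$-norm, with a loss of $\exp(O((\log\log n)^2))$. Leng's bound for the Gowers uniformity of the primes absorbs this loss. We may thus replace all four primes by a sieve model, which Kloosterman's circle method handles.

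Erdős [3] used moduli with many prime factors to find integers with many representations by squares of primes. A product of primes congruent to $1$ modulo $4$ also appears in [21]. Frantzikinakis and Host [4], and Green and Sawhney [8], combined factorisation in quadratic rings with Cauchy's inequality and Gowers norms.

## 2. Tools

Throughout, $N$ is a large integer, $[N]=\{1,\dots,N\}$, and
$$L=\log N,\qquad z=\exp(L^{1/10}),\qquad W=\prod_{p\le z}p.$$
We write $e(\theta)=e^{2\pi i\theta}$, $|x|$ for the supremum norm, and $\tau(m)$ for the number of positive divisors of $m\ne0$. Implied constants may depend on $Q,w,\mathcal I,A,\varepsilon$, but never on $N$ or $t$.

Functions on $[N]$ are extended by zero. For such a function, set
$$\|f\|^8=N^{-4}\sum_{x\in\mathbb Z,\ h\in\mathbb Z^3}\ \prod_{\omega\in\{0,1\}^3}\mathcal C^{\omega_1+\omega_2+\omega_3}f(x+\omega\cdot h),$$
where $\mathcal C$ is complex conjugation. Up to a bounded factor this is the Gowers $U^3[N]$-norm. It is unchanged when $f(x)$ is multiplied by $e(\theta x)$.

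### The model for the primes

Fix the small absolute constant $c_0$ of [18, §4]. There is at most one primitive real character $\chi$, of conductor $q_0\le z$, whose $L$-function has a real zero $\beta\in[1-c_0/\log z,1)$. If there is none, put $\chi=0$ and $q_0=\beta=1$. For $m\in[N]$, define
$$\Lambda_W(m)=\frac W{\varphi(W)}1_{(m,W)=1},\qquad \widetilde\Lambda(m)=\Lambda_W(m)\big(1-\chi(m)m^{\beta-1}\big).$$
This model is due to Tao and Teräväinen [22].

**Theorem A** (Leng [16, Theorem 2 and abstract]). *There is an absolute constant $c\in(0,1/2)$ such that, with $\Lambda$ restricted to $[N]$,*
$$\|\Lambda-\widetilde\Lambda\|\ll\exp(-L^c),\qquad \|\Lambda-\Lambda_W\|\ll_AL^{-A}\quad\text{for every }A>0.$$

The first estimate is also [18, Proposition 4.6], in exactly this normalisation of the model.

Let $\vartheta(m)=\log m$ if $m$ is a prime in $(z,N]$, and $\vartheta(m)=0$ otherwise. The function $\Lambda-\vartheta$ is supported on $O(N^{1/2})$ elements of $[N]$, so its norm is $O(LN^{-1/16})$. Hence

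$$\|\vartheta-\widetilde\Lambda\|\ll\exp(-L^c).\tag{2}$$

Both $\vartheta$ and $\widetilde\Lambda$ take values in $[0,L]$ and are supported on integers coprime to $W$.

### Classical results

**Shiu's theorem** [20]. If $(b,d)=1$ and $d\le X^{1/2}$, then
$$\sum_{k\le X,\ k\equiv b\ (d)}\tau(k)^3\ll\frac X{\varphi(d)}(\log X)^7.$$

**The fundamental lemma of the sieve** [12, Lemma 6.3; 5, Theorem 6.9]. Let $(a_m)$ be a finite non-negative sequence and $\mathcal P$ a set of primes at most $z$. Suppose that $\sum_{d\mid m}a_m=g(d)X+r_d$ for squarefree $d$ composed of primes in $\mathcal P$, where $g$ is multiplicative and $0\le g(p)\le\min(1/2,\kappa/p)$. Then, for $D\ge z$, the sum of $a_m$ over those $m$ with no prime factor in $\mathcal P$ equals
$$X\prod_{p\in\mathcal P}(1-g(p))\big(1+O_\kappa(e^{-\log D/\log z})\big)+O\Big(\sum_{d\le D}|r_d|\Big).$$

**Weil's bound** [12, Corollary 11.12]. For all integers $m,m'$,
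$$\sum_{a\bmod q}^{*}e\big((ma+m'\bar a)/q\big)\ll q^{1/2+\varepsilon}(m,q)^{1/2}.$$

**The Lang–Weil estimate** [15]. An absolutely irreducible quartic polynomial in four variables over $\mathbb F_\ell$ has $\ell^3+O(\ell^{5/2})$ zeros, with an absolute implied constant.

We also need the generalised von Neumann inequality (compare [9]), with explicit dependence on the coefficients.

**Lemma 4.** *Let $\psi_1,\dots,\psi_4$ be pairwise linearly independent linear forms on $\mathbb Z^2$, with integer coefficients of size at most $T$. Let $\mathcal R\subseteq\mathbb Z^2$ be a residue class to any modulus. If $g_1,\dots,g_4:[N]\to\mathbb C$ are bounded by $1$, then*
$$\sum_{\zeta\in\mathcal R}\prod_{i=1}^4g_i(\psi_i(\zeta))\ll T^4N^2\min_i\|g_i\|.$$

*Proof.* Let $d=\det(\psi_1,\psi_2)$. By Cramer's rule, $d\psi_j=a_j\psi_1+b_j\psi_2$ for $j=3,4$, where $d,a_j,b_j$ are integers of size at most $2T^2$. Our sum is the sum of $\prod g_i(m_i)$ over $m\in[N]^4$ satisfying
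$$dm_j=a_jm_1+b_jm_2\quad(j=3,4),\qquad(m_1,m_2)\in(\psi_1,\psi_2)(\mathcal R).$$
The last set is a coset of a subgroup of finite index. Its indicator is an average of functions $e(\theta_0+\theta_1m_1+\theta_2m_2)$. Absorbing these into $g_1$ and $g_2$, we may drop that condition.

Choose a prime $\ell\in(10T^2N,20T^2N]$. The two equations are equivalent to the corresponding congruences modulo $\ell$. The sum is now $\sum_{\zeta\in\mathbb F_\ell^2}\prod g_i(\psi_i(\zeta))$, and the forms remain pairwise independent modulo $\ell$.

Fix $i$. For each $j\ne i$ choose $v_j\in\mathbb F_\ell^2$ with $\psi_j(v_j)=0$ and $\psi_i(v_j)=1$. Replace $\zeta$ by $\zeta+\sum_{j\ne i}h_jv_j$ and average over the $h_j\in\mathbb F_\ell$. For $j\ne i$, the factor containing $g_j$ is independent of $h_j$. Three applications of Cauchy's inequality therefore bound the sum by $\ell^2\|g_i\|_{U^3(\mathbb F_\ell)}\le\ell^2\|g_i\|$. ∎

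## 3. The main estimate

Let $\Phi(x,y)=ax^2+bxy+cy^2$ be admissible, with $\Delta=b^2-4ac$. Call a prime $p$ *good for $\Phi$* if $p\nmid2ac\Delta$ and $p=u^2-\Delta v^2$ for some integers $u,v$. Modulo a good prime, the zeros of $\Phi$ form exactly two lines, and neither is a coordinate axis.

For large $X$ there are $\gg X/\log X$ good primes in $(X,2X]$. If $\Delta=d^2$, every large $p\equiv1\pmod{2d}$ is good, with $u=(p+1)/2$ and $v=(p-1)/(2d)$. Otherwise, apply the prime ideal theorem for ray classes in $\mathbb Q(\sqrt\Delta)$. The norm of a degree-one prime ideal has the required form whenever the ideal has a totally positive generator congruent to $1$ modulo the conductor of $\mathbb Z[\sqrt\Delta]$.

We shall use the standard bound

$$\#\{\zeta\in\mathbb Z^2:|\zeta|\le N^2,\ \Phi(\zeta)=m\}\ll L\tau(m)\qquad(m\ne0).\tag{3}$$

To see it, write $4a\Phi=(2ax+by)^2-\Delta y^2$. If $\Delta$ is a square, factorise. Otherwise there are at most $\tau(4am)$ ideals of norm $|4am|$, and each has $O(L)$ generators whose conjugates are $O(N^2)$.

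The next lemma supplies the analogue of the Gaussian integers of norm $P$.

**Lemma 5.** *Let $P$ be a product of $K$ distinct good primes, each sufficiently large in terms of $\Phi$. There is a set $\Gamma$ of $2^K$ integral $2\times2$ matrices, of determinant $P$ and with entries of size at most $P^2$, with the following properties.*

1. *$\Phi(\gamma\zeta)=P\,\Phi(\zeta)$ for all $\gamma\in\Gamma$ and $\zeta\in\mathbb Z^2$.*
2. *Every $x\in\mathbb Z^2$ with $P\mid\Phi(x)$ and $(x_1,P)=1$ equals $\gamma\zeta$ for exactly one pair $(\gamma,\zeta)\in\Gamma\times\mathbb Z^2$.*
3. *For each $\gamma\in\Gamma$, the four rows of $\gamma$ and $\gamma'$ are pairwise linearly independent for all but at most four $\gamma'\in\Gamma$.*

*Proof.* Put
$$J=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix}.$$
Then $J^2=\Delta$, $\det(u+vJ)=u^2-\Delta v^2$, and $2\Phi(\zeta)=\det(\zeta,J\zeta)$. The ring $\mathbb Z+\mathbb ZJ$ is commutative, so each of its elements $\gamma$ satisfies $\Phi(\gamma\zeta)=\det(\gamma)\Phi(\zeta)$.

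For each $p\mid P$, write $p=u^2-\Delta v^2$ with $u,v\ll p$. This bound is automatic if $\Delta$ is negative or a square. Otherwise it is achieved on multiplying $u+v\sqrt\Delta$ by a suitable solution of Pell's equation. Let $\gamma_p^\pm=u\pm vJ$, and let $\Gamma$ consist of the products $\prod_{p\mid P}\gamma_p^{\epsilon_p}$ over all choices of signs. Each factor has operator norm at most $p^2$. This gives the bound on the entries, and property 1 is clear.

The lattices $\gamma_p^\pm\mathbb Z^2$ have index $p$, and $\Phi$ vanishes modulo $p$ on both. If they were equal, they would contain $2u\mathbb Z^2$. This would force $p\mid u$ and then $p\mid v$, which is impossible. Thus they are the inverse images of the two zero lines of $\Phi$ modulo $p$.

For $\gamma=\prod\gamma_p^{\epsilon_p}$, commutativity and a comparison of indices give
$$\gamma\mathbb Z^2=\bigcap_{p\mid P}\gamma_p^{\epsilon_p}\mathbb Z^2.$$
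These $2^K$ lattices are distinct. A vector $x$ as in property 2 lies on exactly one zero line modulo each $p\mid P$, so it lies in exactly one of the lattices. This proves property 2.

Since $ac\ne0$, an element of $\mathbb Q+\mathbb QJ$ is determined by either of its rows. Suppose that row $j$ of $\gamma'$ is proportional to row $i$ of $\gamma$. Then $\gamma'$ is determined up to a scalar, and hence, by its determinant, up to sign. This determines the lattice $\gamma'\mathbb Z^2$, and therefore $\gamma'$. There are four pairs $(i,j)$, which proves property 3. ∎

Now let $Q$ and $t$ be as in Theorem 2, and put
$$K=\lceil50\log L\rceil.$$
The integer $tq_0$ has $O(L)$ prime factors. We can therefore choose $2K$ distinct primes in $(L^2,2L^2]$, none dividing $tq_0$, such that the first $K$ are good for $Q_1$ and the last $K$ are good for $Q_2$. Let $P_1$ and $P_2$ be the two products. Then

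$$P_1P_2\le\exp(201(\log L)^2).\tag{4}$$

Put $Y=N^2/(P_1P_2)$. For functions $f_i$ on $[N]$, define
$$R(f_1,f_2,f_3,f_4)=\sum_{\substack{Q(x)=t\\P_1\mid Q_1(x_1,x_2),\ P_2\mid Q_2(x_3,x_4)}}f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4).$$
The natural size of this sum is $4^KY$.

**Proposition 6.** *Suppose that the $f_i$ are bounded by $1$ and supported on integers coprime to $P_1P_2$, and that $\min_i\|f_i\|\le(P_1P_2)^{-10}$. Then*
$$R(f_1,f_2,f_3,f_4)\ll2^{3K/2}L^9Y.$$

*Proof.* By symmetry, assume that the minimum is attained at $i=1$ or $i=2$. Put $F(x_1,x_2)=f_1(x_1)f_2(x_2)$, and let $\Gamma$ be given by Lemma 5 for $Q_1$ and $P_1$. Choose a constant $C_0$ with $|Q_1|\le C_0N^2$ on $[N]^2$. Let $\mathcal Z$ be the set of $\zeta\in\mathbb Z^2$ satisfying

$$P_1Q_1(\zeta)\equiv t\pmod{P_2}\tag{5}$$

together with $|\zeta|\le N^2$ and $|P_1Q_1(\zeta)|\le C_0N^2$. These two inequalities hold automatically whenever $F(\gamma\zeta)\ne0$ for some $\gamma\in\Gamma$. By properties 1 and 2 of Lemma 5,

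$$R=\sum_{\zeta\in\mathcal Z}B(\zeta)\sum_{\gamma\in\Gamma}F(\gamma\zeta),\qquad B(\zeta)=\sum_{Q_2(x_3,x_4)=t-P_1Q_1(\zeta)}f_3(x_3)f_4(x_4).\tag{6}$$

We apply Cauchy's inequality in $\zeta$ and estimate the two factors.

*The first factor.* For $\zeta\in\mathcal Z$, define integers $k_1,k_2$ by
$$k_1=Q_1(\zeta),\qquad P_1k_1+P_2k_2=t.$$
Each determines the other, and $k_j\ll N^2/P_j$. Since $P_1,P_2,t$ are pairwise coprime, $k_1$ lies in a fixed reduced class modulo $P_2$, and $k_2$ lies in a fixed reduced class modulo $P_1$. In particular, neither is zero. Also $\varphi(P_j)\gg P_j$. Summing over the pairs that occur, Shiu's theorem gives
$$\sum_{(k_1,k_2)}\big(\tau(k_1)^3+\tau(k_2)^3\big)\ll YL^7.$$

By (3), each pair arises from $O(L\tau(k_1))$ vectors $\zeta$, and
$$B(\zeta)\ll L\tau(P_2k_2)\le2^KL\tau(k_2).$$
Consequently

$$|\mathcal Z|\ll YL^8,\qquad\sum_{\zeta\in\mathcal Z}|B(\zeta)|^2\ll4^KYL^{10}.\tag{7}$$

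*The second factor.* We have

$$\sum_{\zeta\in\mathcal Z}\Big|\sum_{\gamma\in\Gamma}F(\gamma\zeta)\Big|^2=\sum_{\gamma,\gamma'\in\Gamma}\ \sum_{\zeta\in\mathcal Z}F(\gamma\zeta)\overline{F(\gamma'\zeta)}.\tag{8}$$

At most $4\cdot2^K$ pairs $(\gamma,\gamma')$ are exceptional in property 3 of Lemma 5. They contribute $O(2^K|\mathcal Z|)=O(2^KYL^8)$.

For any other pair, the inner sum may be taken over all $\zeta\in\mathbb Z^2$ satisfying (5), since the additional terms vanish. This is a union of at most $P_2^2$ residue classes modulo $P_2$. On each class, apply Lemma 4 to the four rows of $\gamma$ and $\gamma'$, with functions $f_1,f_2,\overline{f_1},\overline{f_2}$ and $T=P_1^2$. The total contribution of these pairs is
$$\ll4^KP_2^2P_1^8N^2(P_1P_2)^{-10}\le2^KY,$$
because $2^K\le P_1$. Thus (8) is $O(2^KYL^8)$. Together with (6) and (7), this gives $|R|^2\ll8^KY^2L^{18}$. ∎

## 4. Solutions without small prime factors

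In this section $Q(x)=\frac12x^THx$ has $s$ variables and rank $r$, and $t\ll N^2$. We assume that **either $r\ge5$, or $r=s=4$ and $t\ne0$**. The weight $w$ is as in §1.2.

The first lemma is a standard application of Kloosterman's method. We include the proof because we need polynomial dependence on the modulus.

**Lemma 7.** *For $1\le M\le N^{1/5}$ and $b\in\mathbb Z^s$,*
$$\sum_{\substack{Q(x)=t\\x\equiv b\ (M)}}w(x/N)=N^{s-2}\sigma_\infty\prod_p\mu_p(b+M\mathbb Z_p^s)+O(M^{s+1}N^{s-2-1/5}).$$

*Proof.* Let $S(\alpha)=\sum_{x\equiv b\,(M)}w(x/N)e(\alpha(Q(x)-t))$. In the Farey dissection of order $N$, the arc around $a/q$ extends a distance $1/(q(q+q'))$ to the left and $1/(q(q+q''))$ to the right. Here $q',q''\in(N-q,N]$ and $q'\equiv-q''\equiv\bar a\pmod q$. The required sum therefore equals

$$N^{-2}\sum_{q\le N}\int_{|\lambda|\le N/q}\ \sum_{\substack{a\bmod q\\\bar a\in\mathcal J(q,\lambda)}}^{*}S\Big(\frac aq+\frac\lambda{N^2}\Big)\,d\lambda,\tag{9}$$

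where $\mathcal J(q,\lambda)$ is an interval of residues modulo $q$. It contains all residues if $|\lambda|\le N/(2q)$.

Poisson summation gives
$$S\Big(\frac aq+\frac\lambda{N^2}\Big)=N^s\sum_{h\in\mathbb Z^s}G(a,q,h)\,V\Big(\lambda,\frac{Nh}{qM}\Big),$$
where
$$G(a,q,h)=(qM)^{-s}\sum_{\substack{y\bmod qM\\y\equiv b\ (M)}}e\Big(\frac{a(Q(y)-t)}q+\frac{h\cdot y}{qM}\Big),$$
$$V(\lambda,\xi)=\int w(y)\,e\big(\lambda(Q(y)-t/N^2)-\xi\cdot y\big)\,dy.$$

*The integrals.* Squaring and differencing gives $V(\lambda,\xi)\ll(1+|\lambda|)^{-r/2}$, uniformly in $\xi$. Integration by parts gives $V(\lambda,\xi)\ll_A|\xi|^{-A}$ when $|\xi|\ge C_1(1+|\lambda|)$, for a suitable constant $C_1$. Use the first bound for $|h|\le2C_1M$ and the second otherwise. In the ranges of (9), this yields

$$\sum_h\Big|V\Big(\lambda,\frac{Nh}{qM}\Big)\Big|\ll M^s(1+|\lambda|)^{-2}.\tag{10}$$

*The sums.* Substituting $y=b+Mv$ and differencing, we find
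$$|G(a,q,h)|^2\le M^{-2s}q^{-s}\#\{v\bmod q:M^2Hv\equiv0\bmod q\}\ll q^{-r}.$$
Let $E(q)$ be the maximum of $\big|\sum^*_{\bar a\in\mathcal J}G(a,q,h)\big|$ over all $h$ and all intervals $\mathcal J$ of residues. We claim that

$$\sum_{q\ge1}q^{9/20}E(q)\ll MN^\varepsilon.\tag{11}$$

For $r\ge5$ this follows from $E(q)\ll q^{-3/2}$.

For $r=s=4$, write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ coprime to $2M\det H$. By the Chinese remainder theorem, $G(a,q,h)$ is a product of two factors. The first depends on $a$ only modulo $q_1$, and is $O(q_1^{-2})$. On completing the square, the second is
$$\Big(\frac{\det H}{q_2}\Big)q_2^{-2}\,e\Big(\frac{-\bar q_1ta+m\bar a}{q_2}\Big),$$
with an integer $m$ independent of $a$. Once $a$ is fixed modulo $q_1$, the variable $\bar a$ runs through a progression of difference $q_1$ with at most $q_2$ terms. Completing the sum modulo $q_2$ and using Weil's bound, we obtain
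$$E(q)\ll q_1^{-1}q_2^{-3/2+\varepsilon}(t,q_2)^{1/2}.$$
The left side of (11) is therefore $\ll\tau(t)\prod_{p\mid2M\det H}(1-p^{-1/2})^{-1}\ll MN^\varepsilon$, as claimed.

*Conclusion.* By (10) and (11), the parts of (9) with $q>N^{1/2}$ or $|\lambda|>N^{1/4}$ contribute $O(M^{s+1}N^{s-2-9/40+\varepsilon})$. In the remaining range the sum over $a$ is complete. The terms with $h\ne0$ are negligible there, since $|Nh/(qM)|\ge N^{3/10}|h|$. Extending the ranges of $q$ and $\lambda$, with the same error, leaves
$$N^{s-2}\sum_{q\ge1}\sum_{a\bmod q}^*G(a,q,0)\int_{\mathbb R}V(\lambda,0)\,d\lambda.$$
The integral is $\sigma_\infty$ by Fourier inversion. The series over $q$ converges absolutely. By the Chinese remainder theorem and orthogonality, it equals $\prod_p\mu_p(b+M\mathbb Z_p^s)$. ∎

Fix a large constant $p_0$ such that $H$ has rank $r$ modulo every prime $p>p_0$. Let $p>p_0$, and let $U$ be either $\mathbb Z_p^s$ or $(\mathbb Z_p^\times)^s$. Orthogonality gives
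$$\mu_p(U)=\operatorname{vol}(U)+\sum_{k\ge1}\ \sum_{a\bmod p^k}^*\int_Ue\big(a(Q(x)-t)/p^k\big)\,dx.$$
The indicator of $U$ is a combination of additive characters whose coefficients have absolute sum at most $2^s$. By differencing, each integral has size at most $2^sp^{-kr/2}$. Hence

$$|\mu_p(U)-\operatorname{vol}(U)|\le2^s\sum_{k\ge1}\varphi(p^k)p^{-kr/2}\le2^sp^{1-r/2}.\tag{12}$$

If $r=s=4$ and $p\nmid t$, the Gauss sum evaluation above gives $\mu_p(\mathbb Z_p^4)=1+O(p^{-2})$. In that case $t$ has only $O(L)$ prime factors. Thus, under either of our hypotheses,

$$\prod_{p>z}\mu_p(\mathbb Z_p^s)=1+O(z^{-1/2}).\tag{13}$$

**Lemma 8.** *Let $M\le z^2$ be divisible by every prime $p\le p_0$ and by no prime greater than $z$. Let $b\in\mathbb Z^s$ have all coordinates coprime to $M$. Then*
$$\sum_{\substack{Q(x)=t\\x\equiv b\ (M)}}w(x/N)\prod_{i=1}^s\Lambda_W(x_i)=\big(1+O(z^{-1/2})\big)N^{s-2}\sigma_\infty\,\mathfrak S(b)+O(N^{s-2-1/10}),$$
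*where*
$$\mathfrak S(b)=\Big(\frac W{\varphi(W)}\Big)^s\prod_{p\mid M}\mu_p(b+M\mathbb Z_p^s)\prod_{p\le z,\ p\nmid M}\mu_p\big((\mathbb Z_p^\times)^s\big).$$

*Proof.* Sift the products $x_1\cdots x_s$, counted with weight $w(x/N)$, by the primes $p\le z$ not dividing $M$. Put
$$X=N^{s-2}\sigma_\infty\prod_p\mu_p(b+M\mathbb Z_p^s),\qquad g(p)=1-\frac{\mu_p((\mathbb Z_p^\times)^s)}{\mu_p(\mathbb Z_p^s)}.$$
By (12), $0\le g(p)\ll1/p$, and $g(p)\le1/2$ if $p_0$ is large enough.

Let $D=N^{1/(40s+40)}$. For squarefree $d\le D$ coprime to $M$, the conditions $x\equiv b\pmod M$ and $d\mid x_1\cdots x_s$ define at most $d^s$ classes modulo $dM$. By Lemma 7, their total weight is $g(d)X+r_d$, where
$$r_d\ll d^{2s+1}M^{s+1}N^{s-2-1/5}.$$
So $\sum_{d\le D}|r_d|\ll N^{s-2-3/20+\varepsilon}$. Also $\log D/\log z\gg L^{9/10}$. The lemma follows from the fundamental lemma and (13), on multiplying by $(W/\varphi(W))^s\ll L^s$. ∎

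## 5. Proof of Theorem 2

We keep the notation of §3. We first show that

$$R(\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda)\gg4^KYL^{-2}.\tag{14}$$

The gradient of $Q$ does not vanish on $(0,1)^4$. By compactness we may fix a weight $0\le w\le1$ such that $\sigma_\infty\gg1$ whenever $t/N^2\in\mathcal I$.

Let $M$ be the least common multiple of $q_0$, $P_1P_2$ and $\prod_{p\le p_0}p$. By (4), it satisfies the hypotheses of Lemma 8. Let $\mathcal B$ be the set of $b\in((\mathbb Z/M\mathbb Z)^\times)^4$ with
$$P_1\mid Q_1(b_1,b_2),\qquad P_2\mid Q_2(b_3,b_4).$$
If the exceptional character exists, we also require $\chi(b_i)=-1$ for all $i$. On these classes $\widetilde\Lambda(x_i)\ge\Lambda_W(x_i)$, and $\widetilde\Lambda\ge0$ everywhere. Lemma 8 therefore gives, for some constant $c_1>0$,

$$R(\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda)\ge c_1N^2\sum_{b\in\mathcal B}\mathfrak S(b)-O(M^4N^{19/10}).\tag{15}$$

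We estimate the sum over $b$ one prime at a time.

*Primes $p\le p_0$.* By hypothesis there is a solution $x\in(\mathbb Z_p^\times)^4$. If $p^j$ exactly divides $\det H$, then $Hx\not\equiv0\pmod{p^{j+1}}$. Hensel's lemma gives $\mu_p((\mathbb Z_p^\times)^4)\ge p^{-3(2j+1)}\gg1$, uniformly in $t$.

*Primes $p\mid P_1P_2$.* Suppose that $p\mid P_1$; the other case is symmetric. The congruence $Q_1\equiv0\pmod p$ has $2(p-1)$ solutions in units. Since $p\nmid t$, the congruence $Q_2\equiv t\pmod p$ has at least $p-1$ solutions, and at most four have a zero coordinate. The resulting solutions of $Q\equiv t$ are non-singular, so each class has $\mu_p$-measure $p^{-3}$. These primes together contribute at least
$$\prod_{p\mid P_1P_2}\frac{2(p-1)(p-5)}{p^3}\gg\frac{4^K}{P_1P_2}.$$

*The exceptional character.* Suppose that it exists. Since $\beta\to1$ as $N\to\infty$, and $L(1,\chi)\ne0$ for each fixed character, we have $q_0\to\infty$. The conductor of a primitive real character is an odd squarefree number times $1$, $4$ or $8$. Hence the largest prime factor $\ell$ of $q_0$ tends to infinity, and it divides $M$ exactly once.

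Once $b$ is fixed modulo $M/\ell$, the conditions $\chi(b_i)=-1$ prescribe the four Legendre symbols $(b_i/\ell)$. Choose $d_1,\dots,d_4\in\mathbb F_\ell^\times$ with those symbols, and consider
$$\Psi(y)=Q(d_1y_1^2,\dots,d_4y_4^2).$$
Because $Q_1,Q_2$ are admissible and $\ell$ is large, $\Psi$ is a sum of two binary quartic forms, in separate variables, neither having a repeated factor. It is therefore a non-singular quaternary form, and so is absolutely irreducible. The same is then true of the polynomial $\Psi-t$, whose leading form is $\Psi$.

By Lang–Weil, $\Psi-t$ has $\ell^3+O(\ell^{5/2})$ zeros, of which $O(\ell^2)$ have a zero coordinate. Thus $Q(b)\equiv t\pmod\ell$ has at least $\ell^3/20$ solutions with the prescribed symbols. Each is non-singular. The prime $\ell$ therefore contributes a factor of at least $1/20$, whatever the class of $b$ modulo $M/\ell$.

*The remaining primes $p\le z$.* Each contributes $\mu_p((\mathbb Z_p^\times)^4)\ge1-20/p$, by (12). By Mertens' theorem their product is $\gg(\log z)^{-20}=L^{-2}$.

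Combining these estimates gives
$$\sum_{b\in\mathcal B}\mathfrak S(b)\gg\frac{4^K}{P_1P_2L^2}.$$
Since $M$ and $P_1P_2$ are $N^{o(1)}$, the error in (15) is negligible. This proves (14).

We now pass to the primes. The difference
$$R(\vartheta,\vartheta,\vartheta,\vartheta)-R(\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda,\widetilde\Lambda)$$
telescopes into four terms. In each, one argument is $\vartheta-\widetilde\Lambda$ and the others are $\vartheta$ or $\widetilde\Lambda$. After division by $L$, all these functions are bounded by $1$. They are supported on integers coprime to $P_1P_2$, because $2L^2\le z$. Finally, (2) and (4) give $\|\vartheta-\widetilde\Lambda\|\le(P_1P_2)^{-10}$ for large $N$.

By Proposition 6, the difference is
$$\ll2^{3K/2}L^{13}Y\le4^KYL^{-4},$$
since $2^{K/2}\ge L^{17}$. Comparing with (14), we conclude that
$$R(\vartheta,\vartheta,\vartheta,\vartheta)\gg4^KYL^{-2}.$$
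Each prime solution has weight at most $L^4$. The number of prime solutions is therefore $\gg4^KL^{-6}Y$, and so exceeds $Y$ for large $N$. In view of (4), this proves Theorem 2, and with it Theorem 1. ∎

## 6. Proof of Theorem 3

In seven variables no divisibility conditions are needed: the $U^3$-norm controls the full count.

**Proposition 9.** *Let $Q$ be generic in $s\ge7$ variables. If $f_1,\dots,f_s:[N]\to\mathbb C$ are bounded by $1$, then*
$$\sum_{Q(x)=t}\prod_{i=1}^sf_i(x_i)\ll N^{s-2}L\min_i\|f_i\|.$$

*Proof.* Genericity is invariant under permutations, so assume that the minimum is attained at $i=7$. Let $C$ be a large constant. For $d\in\mathbb Z^2$, put
$$\nu(d)=\#\{u\in\mathbb Z^2:|u|\le2CN,\ d\cdot u=0\}.$$
Then $\nu(0)\ll N^2$, and $\nu(d)\ll1+N\gcd(d_1,d_2)/|d|$ for $d\ne0$. Hence

$$\sum_{|d|\le CN}\nu(d)\ll N^2L.\tag{16}$$

Write $x=(v,y)$ with $v=(x_1,x_2)$ and $y=(y_3,\dots,y_s)$. Then
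$$Q(x)=Q(v,0)+v\cdot u(y)+Q(0,y),$$
where $u(y)\in\mathbb Z^2$ consists of the first two coordinates of $H(0,y)$. Our sum equals $\sum_{|u|\le CN}\sum_m\rho_1(u,t-m)\rho_2(u,m)$, where
$$\rho_1(u,m)=\sum_{Q(v,0)+v\cdot u=m}f_1(v_1)f_2(v_2),\qquad \rho_2(u,m)=\sum_{\substack{u(y)=u\\Q(0,y)=m}}\ \prod_{i\ge3}f_i(y_i).$$

Given $v,v'$, the equation $(v-v')\cdot u=Q(v',0)-Q(v,0)$ has at most $\nu(v-v')$ solutions with $|u|\le CN$. By (16),

$$\sum_{|u|\le CN}\sum_m|\rho_1(u,m)|^2\ll N^4L.\tag{17}$$

To treat $\rho_2$, put
$$A_i(k,\theta)=\sum_yf_i(y+k)\overline{f_i(y)}e(\theta y),\qquad a(k)=\sup_\theta|A_7(k,\theta)|.$$
For $h\in\mathbb Z^s$ write $\lambda=Hh$. Let $\mathcal H$ be the set of $h$ with $|h|<N$ and $h_1=h_2=\lambda_1=\lambda_2=0$. Expanding the square gives
$$\sum_{u,m}|\rho_2(u,m)|^2=\sum_{h\in\mathcal H}\int_0^1e(\alpha Q(h))\prod_{i=3}^sA_i(h_i,\alpha\lambda_i)\,d\alpha.$$
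Use $|A_i|\le N$ for $i\ge8$, and $|A_3A_4A_5A_6|\le|A_3A_4|^2+|A_5A_6|^2$. By orthogonality,
$$\int_0^1|A_i(h_i,\alpha\lambda_i)A_j(h_j,\alpha\lambda_j)|^2\,d\alpha\le N^2\nu(\lambda_i,\lambda_j).$$
It follows that
$$\sum_{u,m}|\rho_2(u,m)|^2\le N^{s-5}\sum_{h\in\mathcal H}a(h_7)\big(\nu(\lambda_3,\lambda_4)+\nu(\lambda_5,\lambda_6)\big).$$

The minor of $H$ with rows $1,2,3,4$ and columns $3,4,5,6$ is non-zero. Thus $h\in\mathcal H$ is determined by $\lambda_3,\lambda_4,h_7,\dots,h_s$. Using rows $1,2,5,6$, it is also determined by $\lambda_5,\lambda_6,h_7,\dots,h_s$. By (16),

$$\sum_{u,m}|\rho_2(u,m)|^2\ll N^{2s-10}L\sum_{|k|<N}a(k).\tag{18}$$

The trigonometric polynomial $A_7(k,\cdot)^2$ has at most $2N$ terms. Cauchy's inequality and Parseval's identity give
$$\sum_ka(k)^4\le2N\sum_k\int_0^1|A_7(k,\theta)|^4\,d\theta=2N^5\|f_7\|^8.$$
By Hölder's inequality, $\sum_ka(k)\ll N^2\|f_7\|^2$. The proposition now follows from (17), (18) and Cauchy's inequality. ∎

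To prove Theorem 3 we may assume that $t\ll N^2$, since otherwise both the sum and $\sigma_\infty$ vanish. Write
$$w(x/N)=\int\widehat w(\xi)\prod_ie(\xi_ix_i/N)\,d\xi.$$
The function $\widehat w$ is integrable, and linear phases do not change $\|\cdot\|$. Proposition 9 and the second estimate of Theorem A therefore allow us to replace each $\Lambda$ in turn by $\Lambda_W$, with total error $O(N^{s-2}L^{-A})$.

Apply Lemma 8 with $M=\prod_{p\le p_0}p$, and sum over all $b\in((\mathbb Z/M\mathbb Z)^\times)^s$. The result is
$$\big(1+O(z^{-1/2})\big)N^{s-2}\sigma_\infty\prod_{p\le z}\sigma_p+O(N^{s-2-1/10}).$$
The bounds for $V$ and $G$ in Lemma 7 show that $\sigma_\infty\ll1$ and $\sigma_p\ll1$. Since $r\ge5$, (12) gives $\sigma_p=1+O(p^{-3/2})$. The product can therefore be extended to all primes with an error $O(N^{s-2}z^{-1/2})$. This proves Theorem 3. ∎
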